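\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\LL}{{\mathcal L}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Entropy and reflectionless Jacobi matrices]{Entropy bounds for smoothly
generated reflectionless Jacobi matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
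We consider Jacobi matrices whose coefficients are sampled along the orbits of
a diffeomorphism. If the data are $C^\infty$, then absolutely continuous
spectrum forces the coefficients to have zero entropy. Nothing is assumed about
the dynamics or the invariant measure. For $C^r$ data, we prove a truncated
form of Ruelle's inequality, which is optimal up to a constant factor.
\end{abstract}
\maketitle

\section{Introduction}
How much disorder is compatible with absolutely continuous spectrum? We study
this question for \textit{Jacobi matrices}
\[
(Ju)(n)=a(n)u(n+1)+a(n-1)u(n-1)+b(n)u(n)
\]
on $\ell^2(\Z)$ that come from a smooth dynamical system. Let $T$ be a
diffeomorphism of a compact manifold $M$ without boundary, and let $\alpha>0$
and $\beta$ be real functions on $M$. For $x\in M$, the Jacobi matrix $J_x$ has
the coefficients
\[
a(n)=\alpha(T^nx),\qquad b(n)=\beta(T^nx).
\]
Discrete Schr\"odinger operators correspond to $\alpha=1$. We give the
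coefficient sequences the product topology and write $S$ for the shift, so
$SJ_x=J_{Tx}$.

As in \cite{PR}, $\RR(B)$ denotes the set of those $J$ that are
\textit{reflectionless} on the Borel set $B$. This means that all the functions
$g_n(z)=\langle\delta_n,(J-z)^{-1}\delta_n\rangle$ have purely imaginary boundary
values almost everywhere on $B$. By Remling's theorem \cite{Rem}, the set
$\omega(J)$ of limit points of $S^nJ$, $n\to\infty$, lies in
$\RR(\Sigma_{ac})$, where $\Sigma_{ac}$ is the essential support of the
absolutely continuous spectrum on the right half line. So our question is about
the dynamics of $S$ on reflectionless operators. Poltoratski and Remling
\cite{PR} name this as the problem behind their approximation results.

Reflectionless operators are deterministic, in the sense that a half line
determines all the coefficients \cite{Kot,Sim}. This does not exclude smooth
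chaos, where finitely many coefficients will typically determine $x$ anyway.
The Kotani--Last conjecture predicted almost periodicity, but was disproved by
Avila \cite{Av} and by Volberg and Yuditskii \cite{VY}. Avila then raised the
question of which natural conditions on the dynamics do prevent absolutely
continuous spectrum. Our first result says that, in the smooth category,
positive entropy is such a condition.

\begin{Theorem}
\label{T1.1}
Let $T,\alpha,\beta$ be $C^\infty$. If $|B|>0$, then the shift on
$\{J_x:x\in M\}\cap\RR(B)$ has zero topological entropy.

In particular, if $x\in M$ is any point for which the right half line
restriction of $J_x$ has some absolutely continuous spectrum, then
$\omega(J_x)$ has zero topological entropy.
\end{Theorem}

This will follow from an inequality that holds at finite smoothness. Let $\mu$
be an ergodic $T$-invariant probability measure. Denote the Lyapunov exponents
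of $T$, repeated according to multiplicity, by $\lambda_j$, and the Lyapunov
exponent of the transfer matrices of $J_x$ by $\gamma(E)$. Let $I$ be the convex
hull of the almost sure spectrum, and put
\[
\gamma^*=\max_{E\in I}\gamma(E).
\]
By the Thouless formula,
\begin{equation}
\label{thou}
\gamma^*\le\ln|I|-\int\ln\alpha\,d\mu .
\end{equation}
Finally, let $h$ be the \textit{entropy of the coefficients}, that is, the
entropy of $S$ with respect to the image of $\mu$ under $x\mapsto J_x$. Recall
that $J_x$ almost surely has some absolutely continuous spectrum precisely if
$\gamma$ vanishes on a set of positive Lebesgue measure.

\begin{Theorem}
\label{T1.2}
Let $T,\alpha,\beta$ be $C^r$, for an integer $r\ge2$, and let $\mu$ be ergodic.
If $\gamma$ vanishes on a set of positive Lebesgue measure, then
\begin{equation}
\label{main}
h\le\sum_{\lambda_j<0}\min\left\{|\lambda_j|,\frac{2\gamma^*}{r}\right\}.
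\end{equation}
The same is true for the sum over the positive exponents. In particular,
$h\le\gamma^*\dim M/r$.
\end{Theorem}

Without the truncation at $2\gamma^*/r$, this would be Ruelle's inequality.
Neither the size of the absolutely continuous spectrum nor the derivatives of
$\alpha,\beta$ enter the bound. The measure $\mu$ may have zero exponents and no
product structure, and its support need not contain periodic points.

\begin{Corollary}
\label{C1.1}
Suppose that $h>0$. Then $\gamma(E)>0$ for almost every $E$, and $J_x$ almost
surely has no absolutely continuous spectrum, in each of the following cases:\\
(a) $T,\alpha,\beta$ are $C^\infty$;\\
(b) $T,f$ are $C^2$, $\alpha=1$, and $\beta=\epsilon f$, with
$0<|\epsilon|<\epsilon_0(T,\mu,f)$.
\end{Corollary}

If $(T,\mu)$ is a Kolmogorov system, then $h>0$ unless $\alpha,\beta$ are
constant on the support of $\mu$. So the Corollary applies to \textit{all}
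non-constant smooth potentials over ergodic toral automorphisms, hyperbolic or
not, and over time one maps of geodesic flows in negative curvature. Another
example is the standard map $T(x_1,x_2)=(2x_1-x_2+k\sin x_1,x_1)$, $k\ne0$, with
$\alpha=1$, $\beta=k\cos x_1$. Here $x\mapsto J_x$ is at most four to one, so
part (a) applies to every ergodic measure of positive entropy.

The closest earlier result is due to Avila, Damanik, and Zhang \cite{ADZ}. They
treat non-constant H\"older potentials over a subshift of finite type with a
fixed point, for measures with local product structure, and prove that the zero
set of $\gamma$ is discrete. This uses less regularity and says more about the
zero set than we do, but it depends on uniform hyperbolicity and on periodic
orbits. For previous work on the cat map and the doubling map, see
\cite{BS,DK}. For the standard map at large $k$, Bourgain \cite{Bou} showed that
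the exponent, averaged with respect to area, is positive at almost all energies;
see also \cite{SS}. The topological entropy of the map is not the relevant
quantity there or here, since invariant circles can coexist with chaos and
produce absolutely continuous spectrum.

No finite amount of smoothness suffices in Theorem \ref{T1.1}. In fact,
\eqref{main} has the right order of magnitude for every $r$.

\begin{Theorem}
\label{T1.3}
There are an affine diffeomorphism $T$ of $\T^3$, an ergodic measure $\mu$, and
constants $c,C>0$ with the following property. For every $r\ge2$, there is a
$\beta\in C^r(\T^3)$ such that, with $\alpha=1$, the exponent $\gamma$ vanishes
on an interval, $h\ge c$, and $\gamma^*\le Cr$.
\end{Theorem}

The idea behind Theorem \ref{T1.2} is as follows. Let $y$ move along a stable
manifold. The left half of $J_y$ then depends on $y$ in a very sensitive way, and
one expects its $m$ function $m_-(y,z)$ to have only limited smoothness in $y$.
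We show that it is $C^r$ on the set of those $y$ for which $J_y$ is
reflectionless. This is first seen for $z$ near the absolutely continuous
spectrum, and we then continue the \textit{obstruction} to smoothness
analytically in $z$. Since the coefficients are rational functions of low degree
of the moments of $m_-$, a smooth family of $m$ functions cannot produce many
different coefficient sequences.

Several of the tools are adapted from smooth dynamics. We use stable holonomies,
as in \cite{ADZ,BGV}, and a simple version of the normal forms for contractions
\cite{GK,KS}. The combination of Taylor approximation with real algebraic
geometry is Yomdin's method \cite{Yom}.

Section 2 collects what we need from spectral theory and derives Theorem
\ref{T1.1} and Corollary \ref{C1.1} from Theorem \ref{T1.2}. Section 3 deals with
stable manifolds. The smoothness of $m_-$ is established in Section 4, and the
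proof of Theorem \ref{T1.2} is completed in Section 5. Theorem \ref{T1.3} is
proved in Section 6.

\section{Transfer matrices and $m$ functions}
A general reference for this section is \cite{Teschl}. If $J_xu=zu$, then the
vectors $U_n=(u(n),a(n-1)u(n-1))^t$ satisfy $U_{n+1}=A(T^nx,z)U_n$, with
\[
A(x,z)=\begin{pmatrix}(z-\beta(x))/\alpha(x)&-1/\alpha(x)\\ \alpha(x)&0
\end{pmatrix}.
\]
We write $U_n=A_n(x,z)U_0$ for $n\in\Z$. Then $\det A_n=1$, so
$\|A_n^{-1}\|=\|A_n\|$, and
$\gamma(z)=\inf_{n\ge1}n^{-1}\int\ln\|A_n(x,z)\|\,d\mu(x)$.

Let $X$ be the support of $\mu$. The Ishii--Pastur--Kotani theorem says that,
almost surely, $B_0=\{E\in\R:\gamma(E)=0\}$ is an essential support of the
absolutely continuous spectrum of $J_x$, and $J_x\in\RR(B_0)$; see
\cite{Kot,Sim}, \cite[Chapter 5]{Teschl}, and \cite{Rem}. The conditions
$J\in\RR(B_0)$ and $\sigma(J)\subset I$ are preserved under limits
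\cite[Proposition 3.1]{PR}, so they hold for all $J_x$, $x\in X$.

For $x\in X$ and $z\in\C\setminus I$, let $u_\pm$ be the solutions that are square
summable at $\pm\infty$. Their initial vectors $U_0$ are multiples of
\[
v_\pm(x,z)=(1,\pm m_\pm(x,z))^t,
\]
where
\[
m_-(x,z)=\int\frac{d\nu_-(E)}{E-z},\qquad
m_+(x,z)=z-b(0)+\int\frac{d\nu_+(E)}{E-z}.
\]
Here $\nu_-$, $\nu_+$ are the spectral measures of the half lines $n\le-1$ and
$n\ge1$, normalized as in \cite{PR} to have masses $a(-1)^2$ and $a(0)^2$. We
have $g_0=-1/(m_++m_-)$. If $J_x\in\RR(B)$, then $m_+=-\overline{m_-}$ almost
everywhere on $B$ \cite[Section 2]{PR}, that is,
\begin{equation}
\label{refl}
v_-(x,E)=\overline{v_+(x,E)}\qquad\textrm{for almost every }E\in B.
\end{equation}

The functions $g_0$ and $-1/m_+$ are Cauchy transforms of probability measures
on $I$. It follows that
\begin{equation}
\label{bdd}
m_+,\ m_-,\ g_0,\ 1/m_+,\ 1/g_0\quad\textrm{are bounded,}
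\end{equation}
uniformly for $x\in X$ and $z$ in compact subsets of $\C\setminus I$.

In terms of the Wronskian $W=a(n)(u_+(n+1)u_-(n)-u_+(n)u_-(n+1))$, the resolvent
has the matrix elements $u_-(n)u_+(m)/W$ for $n\le m$. Hence
\begin{equation}
\label{tele}
\frac{g_n}{u_+(n)^2}=\frac{u_-(n)}{Wu_+(n)},\qquad
\frac{g_n}{u_+(n)^2}-\frac{g_{n+1}}{u_+(n+1)^2}=\frac1{a(n)u_+(n)u_+(n+1)} .
\end{equation}

\begin{Lemma}
\label{L2.1}
If $\kappa>\gamma(E)$, then there is an open disk $D$ about $E$ such that for
almost every $x$,
\[
\sup_{z\in D}\|A_n(x,z)\|\le C(x)e^{\kappa|n|}\qquad(n\in\Z).
\]
\end{Lemma}
\begin{proof}
Choose $N$ with $\int\ln\|A_N(x,E)\|\,d\mu<\kappa N$, and put
$\phi_n(x)=\ln\sup_{z\in D}\|A_n(x,z)\|$. If $D$ is small, then
$\int\phi_{-N}\,d\mu=\int\phi_N\,d\mu<\kappa N$. Now apply the subadditive
ergodic theorem, once for $T$ and once for $T^{-1}$.
\end{proof}

Let us now assume Theorem \ref{T1.2} and deduce its consequences.

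\begin{proof}[Proof of Theorem \ref{T1.1}]
The set $Y=\{J_x:x\in M\}\cap\RR(B)$ is compact and invariant. Every ergodic
measure on $Y$ is the image of an ergodic measure $\mu$ on $M$. For this $\mu$,
almost every $J_x$ has absolutely continuous spectrum on $B$, so $|B_0|>0$.
Letting $r\to\infty$ in Theorem \ref{T1.2}, we obtain $h=0$. The first claim now
follows from the variational principle, and the second from Remling's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1.1}]
For (a), let $r\to\infty$ again. In (b), $h$ does not depend on $\epsilon\ne0$.
The exponent $\gamma$ is upper semicontinuous in $(E,\epsilon)$ and vanishes on
$[-2,2]\times\{0\}$, and $|E|\le2+|\epsilon|\,\|f\|_\infty$ on $I$. So
$\gamma^*\to0$ as $\epsilon\to0$, and \eqref{main} fails for small $\epsilon$.
\end{proof}

\section{Stable manifolds}
In Sections 3--5, the hypotheses of Theorem \ref{T1.2} are in force. Fix a
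$\chi>2\gamma^*/r$ such that $-\chi$ is not one of the $\lambda_j$, and then
fix $\kappa,s$ with
\begin{equation}
\label{const}
2\gamma^*<2\kappa<s<r\chi .
\end{equation}
Let $d$ be the number of exponents $\lambda_j<-\chi$. Our goal is the inequality
\begin{equation}
\label{goal}
h\le d\chi+\sum_{-\chi<\lambda_j<0}|\lambda_j| .
\end{equation}
For $d=0$, this follows from Ruelle's inequality for $T^{-1}$, so we assume that
$d\ge1$. We will work on the strong stable manifolds
\[
W_\chi(x)=\Bigl\{y\in M:\limsup_{n\to\infty}\frac1n\ln\dist(T^nx,T^ny)<-\chi\Bigr\}.
\]

A \textit{patch} at $x$ is a $C^r$ map $y:Q\to M$, defined on a compact cube
$Q\subset\R^d$, with the following property. There is a finite-dimensional space
$\VV\subset C^r(Q)$ such that for every $f\in C^r(M)$, the functions
$f_n(t)=f(T^ny(t))-f(T^nx)$ satisfy
\begin{equation}
\label{patch}
\|f_n\|_{C^r}=O(e^{-\chi n}),\qquad \dist_{C^r}(f_n,\VV)=O(e^{-sn})
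\end{equation}
as $n\to\infty$. The point of the second estimate is that $\VV$ is independent
of $n$.

\begin{Proposition}
\label{P3.1}
For almost every $x$, the set $W_\chi(x)$ is covered by the images of countably
many patches at $x$.
\end{Proposition}

Both parts of \eqref{patch} will come from the following standard fact.

\begin{Lemma}
\label{L3.1}
Let $\LL:M\to GL(k,\R)$ be measurable, with $\LL^{\pm1}$ bounded. For almost
every $x$ and all $0<s_1<s_2$, there are matrices $G(n,m)$, $n,m\ge0$, such that
\[
\sum_m\|G(n,m)\|e^{-s_2m}\le Ce^{-s_1n},
\]
and, whenever $\phi_m=O(e^{-s_2m})$, the sequence
$\eta_n=(G\phi)_n=\sum_mG(n,m)\phi_m$ solves $\eta_{n+1}=\LL(T^nx)\eta_n+\phi_n$.
\end{Lemma}
\begin{proof}
By Oseledets' theorem, the homogeneous equation has a basis of solutions
$e_j(n)$, with dual basis $e_j^*(n)$, such that
$|e_j(n)|=e^{\theta_jn+o(n)}$ and $|e_j^*(n)|=e^{-\theta_jn+o(n)}$. Pick
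$\sigma\in(s_1,s_2)$ and put
\[
G(n,m)=\begin{cases}\phantom{-}\sum_{\theta_j\le-\sigma}e_j(n)e_j^*(m+1)&m<n\\
-\sum_{\theta_j>-\sigma}e_j(n)e_j^*(m+1)&m\ge n.\end{cases}
\]
Then $\|G(n,m)\|\le C_\epsilon e^{-\sigma(n-m)+\epsilon(n+m)}$ for all
$\epsilon>0$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3.1}]
By translating the charts of a finite atlas, we obtain a measurable family of
charts of a fixed size, one centered at each point of $M$. In the charts at
$T^nx$ and $T^{n+1}x$, the map $T$ takes the form
$F_n(\eta)=L_n\eta+R_n(\eta)$, with $R_n(0)=0$, $DR_n(0)=0$. The derivatives of
the $F_n$ up to order $r$ are uniformly bounded and uniformly equicontinuous.

For large $N$, let $\mathcal B_N$ be the open unit ball in the space of sequences
$(\eta_n)_{n\ge N}$ with the norm $\sup e^{\chi n}|\eta_n|$. Take $G$ from Lemma
\ref{L3.1}, for the derivative of $T$ and $s_1=3\chi/2$, $s_2=2\chi$. Define
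\[
\mathcal K(\eta)_n=\sum_{m\ge N}G(n,m)R_m(\eta_m)\qquad(n\ge N).
\]
On $|\eta|<1$, the rescaled maps $e^{2\chi m}R_m(e^{-\chi m}\eta)$ also have
uniformly bounded and uniformly equicontinuous derivatives up to order $r$. Thus
$\mathcal K$ is $C^r$ on $\mathcal B_N$, and $\|D\mathcal K\|\le Ce^{-\chi N/2}$.
So for large $N$, the map $1-\mathcal K$ is a $C^r$ diffeomorphism from
$\mathcal B_N$ onto an open set $\mathcal O_N$.

A sequence $\eta\in\mathcal B_N$ is an orbit, $\eta_{n+1}=F_n(\eta_n)$, if and
only if $\eta-\mathcal K(\eta)$ solves the linearized equation. The solutions of
this equation that have finite norm form a $d$-dimensional space $V_N$. Hence
the orbits in $\mathcal B_N$ are given by $\eta(t)=(1-\mathcal K)^{-1}t$,
$t\in\mathcal O_N\cap V_N$. Write this parameter set as a countable union of
compact cubes $Q$, and let $y(t)\in M$ be the point whose orbit is represented by
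$\eta(t)$. The orbit of any point of $W_\chi(x)$ lies in $\mathcal B_N$ for all
large $N$, so these maps, for all $N$ and $Q$, cover $W_\chi(x)$. Moreover,
\begin{equation}
\label{eta}
\|\eta_n\|_{C^r(Q)}\le Ce^{-\chi n},
\end{equation}
and this gives the first part of \eqref{patch}.

By \eqref{eta} and the chain rule, $\|\varphi\circ\eta_n\|_{C^r(Q)}\le
C\|\varphi\|_{C^r}e^{-r\chi n}$ if all derivatives of $\varphi$ of order less
than $r$ vanish at $0$. Let $\mathbf j_n(t)$ be the vector of all monomials of
degrees $1,\ldots,r-1$ in the components of $\eta_n(t)$. Taylor's formula shows
that
\[
\mathbf j_{n+1}=\LL(T^nx)\mathbf j_n+\phi_n,\qquad
\|\phi_n\|_{C^r(Q)}\le Ce^{-r\chi n}.
\]
Here $\LL$ describes the action of $T$ on $(r-1)$-jets, so $\LL^{\pm1}$ are
bounded. Take $G$ from Lemma \ref{L3.1}, now for this $\LL$ and $s_1=s$,
$s_2=r\chi$. Then $\|(G\phi)_n\|_{C^r(Q)}\le Ce^{-sn}$, and
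$\mathbf j_n-(G\phi)_n$ solves the homogeneous equation for $n\ge N$. Its
components therefore lie in the span $\VV$ of the components of
$\mathbf j_N-(G\phi)_N$. Up to an error $O(e^{-r\chi n})$, the function $f_n$ is
a linear combination of the components of $\mathbf j_n$, with bounded
coefficients. This proves the second part of \eqref{patch}.
\end{proof}

\section{Smoothness of the $m$ functions}
Let $E_0\in B_0\subset I$ be a point of density of $B_0$. By Lemma \ref{L2.1},
there is a disk $D_0$ about $E_0$ such that for almost every $x$,
\begin{equation}
\label{slow}
\|A_n(x,z)\|\le C(x)e^{\chi n/10}\qquad(z\in D_0,\ n\ge0).
\end{equation}
By the same Lemma and the compactness of $I$, we can choose $\delta>0$ so small
that the domain
\[
\Omega=\{z\in\C:\delta<\dist(z,I)<2\delta\}
\]
meets $D_0\cap\C^+$, and for almost every $x$,
\begin{equation}
\label{growth}
\|A_n(x,z)\|\le C(x)e^{\kappa|n|}\qquad(z\in\Omega,\ n\in\Z).
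\end{equation}
Note that $\Omega$ is connected and surrounds $I$.

\begin{Proposition}
\label{P4.1}
Suppose that $x\in X$ satisfies \eqref{slow}, \eqref{growth}. Let $y:Q\to M$ be a
patch at $x$, and put $Z=\{t\in Q:y(t)\in X\}$. Then there are $n_0\ge1$ and a
bounded continuous map $\Omega\to C^r(Q)$, $z\mapsto F(\cdot,z)$, such that
\[
m_-(T^{n_0}y(t),z)=F(t,z)\qquad(t\in Z,\ z\in\Omega).
\]
\end{Proposition}

We begin near $E_0$. This is the only place where the reflectionless property
is used. Let $u(n)=u(n,z)$ be the solution $u_+$ of $J_x$, with $u(0)=1$. Its
vectors are $U_n=u(n)v_+(T^nx,z)$, and $|U_n|\ge\|A_n\|^{-1}$. So, by
\eqref{bdd},
\begin{equation}
\label{lower}
|u(n,z)|^{-1}\le C\|A_n(x,z)\|,
\end{equation}
locally uniformly in $z\in\C\setminus I$.

\begin{Lemma}
\label{L4.1}
Let $y=y(t)$, $t\in Z$, and $z\in D_0\cap\C^+$. Then the solution $u_+$ of $J_y$
can be normalized so that $u_+(n)/u(n)\to1$, and with this normalization,
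\[
\frac{g_n(y,z)}{u_+(n)^2}-\frac{g_n(x,z)}{u(n)^2}\to0\qquad(n\to\infty).
\]
\end{Lemma}
\begin{proof}
Put $\HH_n(z)=A_n(x,z)^{-1}A_n(y,z)$. By \eqref{patch} and \eqref{slow},
\[
\HH_{n+1}\HH_n^{-1}-1=A_{n+1}(x)^{-1}\bigl(A(T^ny)-A(T^nx)\bigr)A_n(x)
=O(e^{-8\chi n/10}),
\]
uniformly on $D_0$. So $\HH_n$ converges, at this rate, to a holomorphic matrix
function $\HH$ on $D_0$. It is real on the real axis, and $\det\HH=1$.

For $z\in D_0\cap\C^+$,
\[
\det\bigl(\HH_nv_+(y),v_+(x)\bigr)
=\det\bigl(A_n(y)v_+(y),A_n(x)v_+(x)\bigr)\to0,
\]
because both vectors on the right tend to zero. Thus
$\det(\HH v_+(y),v_+(x))=0$. We take boundary values and complex conjugates.
Since $J_x,J_y\in\RR(B_0)$, we see from \eqref{refl} that
$\det(\HH v_-(y),v_-(x))$ has boundary value zero almost everywhere on
$B_0\cap D_0$. This set has positive measure, and the function becomes bounded
near $E_0$ after division by $(m_-(x,z)+i)(m_-(y,z)+i)$. It therefore vanishes
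on $D_0\cap\C^+$.

So the vectors $A_n(y)\HH^{-1}v_\pm(x)$ represent solutions $u_\pm$ of $J_y$.
They have the same Wronskian as the solutions $A_n(x)v_\pm(x)$ of $J_x$, and
they differ from these by
\[
A_n(x)(\HH_n\HH^{-1}-1)v_\pm(x)=O(e^{-7\chi n/10}).
\]
By \eqref{slow} and \eqref{lower}, it follows that $u_+(n)/u(n)\to1$, and that
the quotients $u_-(n)/u_+(n)$ for $y$ and for $x$ differ by $O(e^{-4\chi n/10})$.
Now use the first identity from \eqref{tele}.
\end{proof}

On $\Omega$, the matrices $\HH_n$ need not converge, but the normalized solution
$u_+$ still exists. Consider sequences of holomorphic maps
$\phi_n:\Omega\to C^r(Q)$, $n\ge n_0$. We say that such a sequence is of
\textit{finite type} if it is uniformly bounded and there is a
finite-dimensional space $\WW\subset C^r(Q)$ with
\[
\sup_{z\in\Omega}\dist_{C^r}(\phi_n(z),\WW)=O(e^{-sn}).
\]
Since $C^r(Q)$ is a Banach algebra, sums and products of sequences of finite type
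are of finite type. If $\phi_n$ is of finite type and
$\|\phi_n\|_{C^r}=O(e^{-\chi n})$, then $1/(1-\phi_n)$ is of finite type for
large $n$. Indeed, it differs from $1+\phi_n+\cdots+\phi_n^{r-1}$ by
$O(e^{-r\chi n})$.

\begin{Lemma}
\label{L4.2}
For a suitable $n_0$, there are vectors $P_n(t,z)\in\C^2$, $n\ge n_0$, with
components of finite type, such that $U_n=u(n,z)P_n(t,z)$ solves
$U_{n+1}=A(T^ny(t),z)U_n$, and
\[
\sup_{z\in\Omega}\|P_n(\cdot,z)-v_+(T^nx,z)\|_{C^r}=O(e^{-\chi n}).
\]
\end{Lemma}
\begin{proof}
The equation reads $P_n=(Y_n+\Delta_n)P_{n+1}$, where
\begin{align*}
Y_n&=\frac{u(n+1)}{u(n)}A(T^nx)^{-1},\\
\Delta_n(t)&=\frac{u(n+1)}{u(n)}\left(A(T^ny(t))^{-1}-A(T^nx)^{-1}\right).
\end{align*}
The factor $u(n+1)/u(n)=\alpha(T^nx)/m_+(T^{n+1}x)$ is bounded by \eqref{bdd}. So
the entries of $\Delta_n$ satisfy \eqref{patch}, uniformly on $\Omega$.

The products $Y_{n,m}=Y_n\cdots Y_{m-1}$ are uniformly bounded. To see this, note
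that $Y_{n,m}$ maps $v_+(T^mx)$ to $v_+(T^nx)$, and it maps $v_-(T^mx)$ to
$v_-(T^nx)$ times the factor
\[
\frac{u_+(m)u_-(n)}{u_+(n)u_-(m)}
=\frac{\langle\delta_n,(J_x-z)^{-1}\delta_m\rangle^2}{g_ng_m},
\]
where all quantities refer to $J_x$. By \eqref{bdd}, this factor and the vectors
$v_\pm$ are bounded, and $\det(v_+,v_-)=1/g_0$ is bounded away from zero.

For $n\ge n_0$, with $n_0$ large, we can therefore solve
\[
P_n=v_+(T^nx)+\sum_{m\ge n}Y_{n,m}\Delta_mP_{m+1}
\]
by iteration in $C^r(Q)$. The term of degree $k$ in the $\Delta_m$ has norm at
most $C(Ce^{-\chi n})^k$. So the terms with $k\ge r$ contribute
$O(e^{-r\chi n})$. In the other terms, we replace the entries of each $\Delta_m$
by their approximations from (the complexification of) $\VV$. The error is
$O(e^{-sn})$. Since $Y_{n,m}$ and $v_+(T^mx)$ do not depend on $t$, the resulting
components lie in the span of the products of fewer than $r$ elements of $\VV$.
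This space is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P4.1}]
Let $p_n=1+O(e^{-\chi n})$ be the first component of $P_n$. After increasing
$n_0$, the sequence
\[
q_n(t,z)=\frac1{\alpha(T^ny(t))\,p_n(t,z)\,p_{n+1}(t,z)}
\]
is of finite type. Let $\WW$ be a corresponding finite-dimensional space that
contains the constants, and let $\Pi$ be a bounded projection on $C^r(Q)$ with
kernel $\WW$. Then $\|\Pi q_n\|_{C^r}=O(e^{-sn})$. By \eqref{growth},
\eqref{lower}, and because $s>2\kappa$, the series
\[
\Psi(\cdot,z)=\sum_{n\ge n_0}\frac{\Pi q_n(\cdot,z)}{u(n,z)u(n+1,z)}
\]
defines a bounded holomorphic map $\Omega\to C^r(Q)$.

For $t\in Z$, the sequence $u(n)p_n(t)$ is the solution $u_+$ of $J_{y(t)}$,
normalized as in Lemma \ref{L4.1}. Put
\[
w_n(t,z)=\frac{g_n(y(t),z)}{u(n,z)^2p_n(t,z)^2}\qquad(t\in Z).
\]
These functions are holomorphic on $\Omega$, and by \eqref{tele},
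\begin{equation}
\label{wdiff}
w_n-w_{n+1}=\frac{q_n}{u(n)u(n+1)} .
\end{equation}
We claim that for every $z\in\Omega$,
\begin{equation}
\label{claim}
\bigl(w_{n_0}(\cdot,z)-\Psi(\cdot,z)\bigr)\big|_Z\in\WW|_Z .
\end{equation}

Let $\ell(\phi)=\sum c_i\phi(t_i)$ be a finite linear combination of evaluations
at points $t_i\in Z$ that vanishes on $\WW$. Then $\ell(\Pi q_n)=\ell(q_n)$, so
\eqref{wdiff} gives
\[
\ell(w_{n_0}-\Psi)=\lim_{n\to\infty}\ell(w_n).
\]
Since $\sum c_i=0$, Lemma \ref{L4.1} shows that the limit is zero for
$z\in\Omega\cap D_0\cap\C^+$. The left-hand side is holomorphic on the connected
set $\Omega$, so it vanishes identically. Now choose $t_1,\ldots,t_k\in Z$ and
$e_1,\ldots,e_k\in\WW$ so that $\phi(t)=\sum e_i(t)\phi(t_i)$ for all
$\phi\in\WW$, $t\in Z$. With $\ell(\phi)=\phi(t)-\sum e_i(t)\phi(t_i)$, we obtain
\[
w_{n_0}(t,z)=\Psi(t,z)+\sum_{i=1}^ke_i(t)\bigl(w_{n_0}(t_i,z)-\Psi(t_i,z)\bigr)
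\qquad(t\in Z).
\]
This proves \eqref{claim}.

The right-hand side of this formula is a bounded holomorphic map
$\Omega\to C^r(Q)$. Multiplying it by $u(n_0)^2p_{n_0}^2$, we obtain such a map
$\widetilde g$ that agrees with $g_{n_0}(y(t),z)$ for $t\in Z$. By \eqref{bdd},
$|\widetilde g|\ge c>0$ on $Z\times\Omega$. Let $\vartheta:\C\to\C$ be a smooth
function with $\vartheta(\zeta)=1/\zeta$ for $|\zeta|\ge c$. The quotient
$\widetilde m_+$ of the second and first components of $P_{n_0}$ agrees with
$m_+(T^{n_0}y(t),z)$ for $t\in Z$. So we can take
$F=-\vartheta(\widetilde g)-\widetilde m_+$.
\end{proof}

\section{The entropy bound}
We first count the coefficient sequences that come from one patch. Let $X_K$ be
the set of those $y\in X$ for which \eqref{growth} holds with the constant $K$.
These sets are closed, and $\mu(X_K)\to1$. A set $Y\subset M$ will be called
$(L,\epsilon)$-\textit{small} if the functions $\alpha\circ T^{-n}$,
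$\beta\circ T^{-n}$, $0\le n<L$, all vary by at most $\epsilon$ on $Y$.

\begin{Proposition}
\label{P5.1}
Let $x$ and $y:Q\to M$ be as in Proposition \ref{P4.1}, and fix $K$ and
$\epsilon>0$. Then, for all large $L$, the set $y(Q)\cap X_K$ is a union of at
most $CL^{2d}e^{d\chi L}$ sets that are $(L,\epsilon)$-small.
\end{Proposition}
\begin{proof}
Consider the parameters $t$ with $y(t)\in X_K$; we call them \textit{good}. In
this proof, $a,b,\nu_-$ refer to the point $T^{n_0}y(t)$. Since $n_0$ is fixed,
it suffices to control $a(-n)$, $b(-n)$ for $1\le n\le L$.

Divide $Q$ into $O(e^{d\chi L})$ cubes of side at most $e^{-\chi L}$, and focus on
one of them. Let $\widehat F(t,z)$ be the Taylor polynomial of degree $r-1$ of
$F(\cdot,z)$ at its center. Let $\Gamma\subset\Omega$ be a curve that winds once
around $I$. For real polynomials $p$, define
\[
\Lambda_t(p)=-\textrm{Re}\,\frac1{2\pi i}\int_\Gamma p(z)\widehat F(t,z)\,dz .
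\]
This is a polynomial in $t$ of degree less than $r$. By Proposition \ref{P4.1}
and Cauchy's formula, we have for good $t$ in our cube that
\[
\left|\Lambda_t(p)-\int p\,d\nu_-\right|\le Ce^{-r\chi L}\max_\Gamma|p| .
\]
The orthonormal polynomials $\pi_j$ of $\nu_-$ are entries of
$A_{-j-1}(T^{n_0}y(t),z)$, so $|\pi_j|\le Ce^{\kappa j}$ on $\Gamma$. Therefore,
for $0\le i,j<L$,
\begin{equation}
\label{gram}
\begin{split}
\Lambda_t(\pi_i\pi_j)&=\delta_{ij}+O(e^{(2\kappa-r\chi)L}),\\
\Lambda_t(E\pi_i\pi_j)&=\int E\pi_i\pi_j\,d\nu_-+O(e^{(2\kappa-r\chi)L}).
\end{split}
\end{equation}
The errors are exponentially small, by \eqref{const}.

For $1\le n\le L$, form the $n\times n$ Hankel matrices
$G_n=(\Lambda_t(E^{i+j}))$ and $G_n'=(\Lambda_t(E^{i+j+1}))$, $0\le i,j<n$. Put
\[
D_n(t)=\det G_n,\qquad\tau_n(t)=\textrm{tr}\,(G_n^{-1}G_n'),
\]
and $D_{-1}=D_0=1$, $\tau_0=0$. We pass from the basis $E^j$ to the basis
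$\pi_j$. The leading coefficient of $\pi_{j-1}$ is $1/(a(-1)\cdots a(-j))$, so
\eqref{gram} shows that
\[
D_n=(1+o(1))\prod_{j=1}^n\bigl(a(-1)\cdots a(-j)\bigr)^2,\qquad
\tau_n=\sum_{j=1}^nb(-j)+o(1).
\]
This holds as $L\to\infty$, uniformly in $n\le L$, in the cube, and in good $t$.
Hence
\[
a(-n)^2=\frac{D_nD_{n-2}}{D_{n-1}^2}+o(1),\qquad b(-n)=\tau_n-\tau_{n-1}+o(1).
\]

The main terms are $2L$ rational functions $\varphi/\psi$ of $t\in\R^d$, with
$\deg\varphi,\deg\psi\le2rL$. At good $t$, they are uniformly bounded, and
$\psi>0$. Fix a sufficiently fine finite grid of numbers $c$, depending on
$\epsilon$ but not on $L$. Then the good $t$ at which all the polynomials
$\varphi-c\psi$ have prescribed signs give values of $a(-n),b(-n)$ that vary by at
most $\epsilon$. Finally, $m$ real polynomials of degree at most $D$ realize at
most $C_d(mD)^d$ sign patterns in $\{-,0,+\}^m$ on $\R^d$
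\cite[Theorem 6.2.1]{Mat}. So each cube contributes $O(L^{2d})$ sets.
\end{proof}

To pass from this count to entropy, we use the theory of Ledrappier and Young
\cite[Part II, Theorem C$'$ and Sections 7, 9]{LY}, for $T^{-1}$. It applies to
every ergodic measure of a $C^2$ diffeomorphism of a compact manifold. It
provides a measurable partition $\xi$ such that $\xi(x)\subset W_\chi(x)$ for
almost every $x$, the partition $T\xi$ refines $\xi$, and
\begin{equation}
\label{LY}
h_\mu(T)-\sum_{-\chi<\lambda_j<0}|\lambda_j|\le H(T\xi\,|\,\xi)\le h_\mu(T)<\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1.2}]
Let $\PP$ be a finite partition of $M$, obtained by pulling back a square grid
under the map $(\alpha,\beta)$. We choose the grid so that its lines have measure
zero. Since $h$ is the supremum of $h_\mu(T,\PP)$ over such partitions, it
suffices to bound $h_\mu(T,\PP)$. For any partition $\mathcal A$, write
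$\mathcal A^L=\bigvee_{n=0}^{L-1}T^n\mathcal A$.

We first show that
\begin{equation}
\label{up}
\limsup_{L\to\infty}\frac1LH(\PP^L|\,\xi)\le d\chi .
\end{equation}
Let $N_\epsilon$ be the set where $(\alpha,\beta)$ is within $\epsilon$ of a grid
line. Let $\EE$ be the partition that consists of $M\setminus N_\epsilon$ and the
sets $P\cap N_\epsilon$, $P\in\PP$. Then $H(\EE)\to0$ as $\epsilon\to0$. Two
points of an $(L,\epsilon)$-small set that lie in the same element of $\EE^L$ also
lie in the same element of $\PP^L$.

Let $\mu_x$ be the conditional measures for $\xi$, and let $\delta'>0$. By
Proposition \ref{P3.1}, for almost every $x$ there are a $K$ and finitely many
patches whose images meet $X_K$ in a set of $\mu_x$ measure at least $1-\delta'$.
Proposition \ref{P5.1} then gives
\[
H_{\mu_x}(\PP^L|\,\EE^L)\le\ln2+\ln\bigl(CL^{2d}e^{d\chi L}\bigr)
+\delta'L\ln\#\PP .
\]
So $\limsup L^{-1}H_{\mu_x}(\PP^L|\,\EE^L)\le d\chi$ almost everywhere. These
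functions are bounded by $\ln\#\PP$, and we can integrate. As
$H(\PP^L|\,\xi)\le LH(\EE)+H(\PP^L|\,\EE^L\vee\xi)$, this proves \eqref{up}.

Next, there is a countable partition $\QQ$ of finite entropy with
$T\xi=\xi\vee\QQ$. Indeed, number the elements of $T\xi$ inside each element of
$\xi$ by decreasing conditional measure. The number $k$ then satisfies
$\int\ln k\,d\mu\le H(T\xi|\,\xi)<\infty$, so its level sets form a partition of
finite entropy. It follows that $T^L\xi=\xi\vee\QQ^L$, and
\[
LH(T\xi|\,\xi)=H(\QQ^L|\,\xi)\le H(\PP^L|\,\xi)+H\bigl((\PP\vee\QQ)^L\bigr)-H(\PP^L).
\]
Divide by $L$ and use \eqref{up}. We obtain
\[
H(T\xi|\,\xi)\le d\chi+h_\mu(T)-h_\mu(T,\PP).
\]
Together with \eqref{LY}, this proves \eqref{goal}.

The right-hand side of \eqref{goal} equals
$\sum_{\lambda_j<0}\min\{|\lambda_j|,\chi\}$, so \eqref{main} follows by letting
$\chi$ decrease to $2\gamma^*/r$. For the positive exponents, apply this to
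$T^{-1}$, $\alpha\circ T^{-1}$, $\beta$. This reflects the Jacobi matrices and
does not change $h$, $\gamma$, or $I$. One of the two sums has at most
$\dim M/2$ terms, which gives the last claim.
\end{proof}

\section{Examples of finite smoothness}
To prove Theorem \ref{T1.3}, we make the potential large at two out of every
three sites. The remaining sites then carry a narrow, almost free band. One of
the three values will supply the entropy, and the other two will be adjusted so
that the band survives.

\begin{proof}[Proof of Theorem \ref{T1.3}]
Let $\Theta=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and define
$T(x,\theta)=(\Theta x,\theta+1/3)$ on $\T^2\times\T$, where $\T=\R/\Z$. Let $\mu$
be the product of Lebesgue measure and the uniform measure on $\{0,1/3,2/3\}$.
Given $V_0,V_1,V_2\in C^r(\T^2)$, a partition of unity in $\theta$ produces a
$\beta\in C^r(\T^3)$ with $\beta(\Theta^jx,j/3)=V_j(x)$ and
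$\|\beta\|_\infty\le\max\|V_j\|_\infty$. Along the orbit of $(x,0)$, we then have
$b(3k+j)=V_j(\Theta^{3k}x)$.

Write $\phi^-=\phi\circ\Theta^{-3}$. With a small $\epsilon>0$ and small real
functions $\sigma,v$ that are still to be found, put
\begin{gather*}
f_1(x)=e^{\cos2\pi x_1},\qquad f_2=\frac{1+\sigma}{f_1},\\
V_1=\frac{f_1}\epsilon,\qquad V_2=\frac{f_2}\epsilon,\qquad
V_0=\epsilon\left(\frac1{f_1}+\frac1{f_2^-}\right)+\epsilon^2v .
\end{gather*}
The process $f_1(\Theta^{3k}x)$ has positive entropy because $\Theta^3$ is a
Kolmogorov system. Hence $h\ge c>0$, independently of $\epsilon,\sigma,v$.

Let $E=\epsilon^2\zeta$. We eliminate $u(3k+1)$ and $u(3k+2)$ from the equation
$Ju=Eu$. For $y_k=u(3k)$, this gives
\begin{equation}
\label{red}
\frac{y_{k+1}}{D}+\frac{y_{k-1}}{D^-}+(v-\zeta+R)y_k=0,
\end{equation}
with the coefficients evaluated at $\Theta^{3k}x$. Here
\begin{align*}
D&=(f_1-\epsilon^3\zeta)(f_2-\epsilon^3\zeta)-\epsilon^2,\\
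R&=\frac1\epsilon\left(\frac1{f_1}-\frac{f_2-\epsilon^3\zeta}{D}
+\frac1{f_2^-}-\frac{f_1^--\epsilon^3\zeta}{D^-}\right).
\end{align*}
The expression in parentheses is $O(\epsilon^2)$, so $R$ is analytic in $\epsilon$
and vanishes at $\epsilon=0$. Write $\zeta=w+1/w$. We look for solutions with
$y_{k+1}=Dqy_k$, where $q=w(1+p(x,w))$. This leads to the equation
\begin{equation}
\label{ric}
\Phi(\epsilon;p,\sigma,v):=q+\frac1{(D^-)^2q^-}+v-\zeta+R=0 .
\end{equation}

Give $C^r(\T^2)$ the algebra norm
$\|\phi\|=\sum_{j\le r}\|D^j\phi\|_\infty/j!$, where $D^j\phi$ denotes the $j$th
derivative. Then $\|f_1^{\pm1}\|$ is bounded independently of $r$. The map
$\phi\mapsto\phi^-$ and its inverse have norm at most $\rho=\|\Theta^3\|^r$. We
seek $p$ in the Banach algebra $\mathcal A$ of Laurent series
$p=\sum_{j\in\Z}p_jw^j$ with real $p_j\in C^r(\T^2)$ and norm
$\sum\rho^{|j|}\|p_j\|$.

We have $\Phi(0;0)=0$, and the derivative with respect to
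$\mathbf u=(p,\sigma,v)$ at this point is
\[
L\mathbf u=wp-w^{-1}p^--2w^{-1}\sigma^-+v .
\]
Split $L=L_0+L_1$, where, with subscripts indicating parts of the Laurent series,
\begin{align*}
L_0\mathbf u&=wp_{\ge0}+v-w^{-1}(p_0+2\sigma)^--w^{-1}p_{<0}^-,\\
L_1\mathbf u&=wp_{<0}-w^{-1}p_{>0}^- .
\end{align*}
The four terms of $L_0\mathbf u$ contain the powers $w^j$ with $j\ge1$, $j=0$,
$j=-1$, and $j\le-2$, respectively. So $L_0$ is an isomorphism onto $\mathcal A$,
and a comparison of coefficients shows that
$\|\mathbf u\|\le C\|L_0\mathbf u\|$ and
$\|L_1\mathbf u\|\le\rho^{-1}\|L_0\mathbf u\|$. Thus $\|L^{-1}\|\le C$. Here and
below, the constants do not depend on $r$.

After complexification, $\Phi$ is holomorphic and bounded by $C\rho$ on the set
$|\epsilon|,\|\mathbf u\|<1/(C\rho)$. By Cauchy's estimates, its first and second
derivatives are $O(\rho^2)$ and $O(\rho^3)$ on a set of half this size. So for
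$\epsilon=c_1\rho^{-5}$, with a small constant $c_1$, the map
$\mathbf u\mapsto\mathbf u-L^{-1}\Phi(\epsilon;\mathbf u)$ is a contraction on a
ball of radius $C\rho^2\epsilon$. We obtain a real solution of \eqref{ric} with
$\|p\|,\|\sigma\|,\|v\|\le1/10$.

Now let $w=e^{i\varphi}$, $\pi/3\le\varphi\le2\pi/3$. Then \eqref{red} has real
coefficients, and $|q-w|\le1/10$, so $1/2\le\textrm{Im}\,q\le2$. The Wronskian
\[
\frac{\textrm{Im}\,(y_{k+1}\overline{y_k})}{D}=|y_k|^2\,\textrm{Im}\,q
\]
is independent of $k$. Hence $y$ and $\overline y$ are linearly independent
bounded solutions, and $\gamma=0$ on $[-\epsilon^2,\epsilon^2]$. Finally,
$\|\beta\|_\infty\le C/\epsilon\le C^r$, so $\gamma^*\le Cr$ by \eqref{thou}.
\end{proof}

\end{document}
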